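\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Fbar}{\overline{\bF}_p}
\newcommand{\Qlb}{\overline{\bQ}_\ell}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tV}{\widetilde V}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sym}{Sym}
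\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\var}{var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Covers of complements of discriminants]{Covers of complements of discriminants and Selmer groups of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the finite covers of the space of smooth Weierstrass equations over $\bP^1$ which parametrise Selmer elements. We prove that their $i$-th Betti number is at most $C^{i+1}$, with $C$ independent of the height and of the characteristic. As an application, for every $n$, the average size of the $n$-Selmer group in this family of elliptic curves over $\bF_q(t)$ is $\sigma(n)+O(q^{-1/2})$ uniformly in the height, and likewise for all the moments predicted by Bhargava, Kane, Lenstra, Poonen and Rains. We deduce that the proportions of all elliptic curves over $\bF_q(t)$ having rank $0$ and rank $1$ both tend to $1/2$ as $q\to\infty$, even when the height tends to infinity first.
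\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the cohomology of finite covers of a complement of a discriminant. We treat the covers whose points over a finite field are elements of Selmer groups, and we bound their Betti numbers independently of the degree of the equations.

Let $V_d$ be the vector space of pairs $f=(a,b)$ of sections of $\cO(4d)$ and $\cO(6d)$ on $\bP^1$. Such a pair defines a Weierstrass surface
\[
    S_f\colon\quad y^2=x^3+a(t)x+b(t),
\]
and we let $U_d\subset V_d$ be the open subset where $S_f$ is smooth. Smoothness is a condition on the first jets of $f$. Aumonier's h-principle \cite{Aum} therefore identifies the homology of $U_d(\bC)$ with that of a space of continuous sections, in a range of degrees growing linearly with $d$. Theorems of this kind are topological counterparts of the density theorems of Poonen \cite{Poo} and Vakil--Wood \cite{VW}, and they account for statistics defined by local conditions.

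\bigskip

The Selmer groups and the rank of an elliptic curve are not of this type. They are governed by the local system $\cV_d$ on $U_d$ whose fibre is the primitive part of $H^2(S_f;\mu_n)$. Its total space is a cover of $U_d$ of degree $n^{12d-4}$. This cover is ramified along the discriminant, which is where the Vassiliev resolution used in \cite{Aum} takes place. We introduce a different method and prove the following.

\begin{theorem}[see Theorem~\ref{thm:main} for full generality]
Let $n,r\geq1$ be integers. There is a constant $C=C(n,r)$ such that, for every $d\geq1$ and every prime $p\nmid 6n$, the total space of $\cV_d^{\oplus r}$ over $\Fbar$ has $i$-th $\ell$-adic Betti number at most $C^{i+1}$ for all $i\geq0$.
\end{theorem}

\subsection{Motivations and applications}

When elliptic curves over a global field are ordered by height, half of them are expected to have rank $0$ and half to have rank $1$. The heuristics of Poonen--Rains \cite{PR} and Bhargava--Kane--Lenstra--Poonen--Rains \cite{BKLPR} refine this. They predict that a finite $\bZ/n$-module $H$ has on average $\#\Sym^2H$ injections into the Selmer group $\Sel_n$. In particular, the average size of $\Sel_n$ should be the sum $\sigma(n)$ of the divisors of $n$.

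For small $n$, Selmer elements are orbits in a linear representation and can be counted. This is how Bhargava and Shankar treat $n\leq5$ over $\bQ$ (see \cite{BS}), and how de Jong \cite{dJ} and Ho--Le Hung--Ng\^o \cite{HLN} treat $n=3$ and $n=2$ over function fields. For general $n$, the following is known.

\begin{theorem}[Landesman, \cite{Lan}]
Fix $n\geq1$ and $d\geq2$. As $q\to\infty$ through prime powers coprime to $2n$, the average size of $\Sel_n(E)$ over the elliptic curves $E/\bF_q(t)$ of height at most $d$ tends to $\sigma(n)$.
\end{theorem}

\noindent Feng, Landesman and Rains \cite{FLR} determined the whole distribution in the same limit. In these results $q$ must be large in terms of $d$, whereas the conjectures concern $d\to\infty$ over a fixed field. Ellenberg and Landesman \cite{EL} reversed the order of the limits in families of \emph{quadratic twists}, following Ellenberg, Venkatesh and Westerland \cite{EVW}. Landesman and Levy \cite{LL} then obtained the exact moments in those families for fixed large $q$. These works rely on the fact that a twist family is a configuration space, so that its covers are Hurwitz spaces. This fails for the family of all elliptic curves, in which the $12d$ singular fibres depend on only $10d+2$ parameters.

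For $f\in U_d(\bF_q)$, let $E_f$ be the generic fibre of $S_f\to\bP^1$. Our main theorem gives the following estimate, in which the error does not depend on $d$.

\begin{theorem}[see Theorem~\ref{thm:moments}]\label{thm:intromoments}
Let $H$ be a $\bZ/n$-module with $r$ generators. There is a constant $C=C(n,r)$ such that, for all $q>C$ coprime to $6n$ and all $d\geq r+2$,
\[
    \bigg|\frac{1}{\#U_d(\bF_q)}\sum_{f\in U_d(\bF_q)}\#\Inj\big(H,\Sel_n(E_f)\big)-\#\Sym^2H\bigg|\leq\frac{C}{\sqrt q}.
\]
\end{theorem}

As $n$ is arbitrary, this determines the ranks in the family of all elliptic curves.

\begin{theorem}[see Theorem~\ref{thm:ranks}]
Let $\varepsilon>0$. For every sufficiently large $q$ coprime to $6$ and \emph{every} $d\geq4$, the proportions of elliptic curves of height $d$ over $\bF_q(t)$ with rank $0$ and with rank $1$ are both within $\varepsilon$ of $1/2$. A proportion at least $1-\varepsilon$ of these curves satisfy the Birch and Swinnerton-Dyer conjecture.
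\end{theorem}

To our knowledge, no estimate uniform in the height was known in this family for general $n$. Let us also say what we do not prove. We bound the Betti numbers of the covers, but we do not show that they stabilise. Accordingly, we do not show that the error in Theorem~\ref{thm:intromoments} tends to zero as $d\to\infty$ with $q$ fixed. Our results are thus the analogues of those of \cite{EL}, rather than of \cite{LL}.

\section{Statement of the main theorem}

We fix integers $n,r\geq1$ for the whole paper. The letter $C$ denotes a constant depending only on $n$ and $r$, whose value may increase from one occurrence to the next. We work over $\Fbar$ with $p\nmid6n$, unless stated otherwise. Cohomology is \'etale cohomology with coefficients in $\Qlb$, where $\ell\neq p$ is an odd prime. We refer to \cite{BBD} for the perverse t-structure. We often use Artin's theorem: for an affine morphism $g$, the functor $Rg_*$ is right t-exact and $Rg_!$ is left t-exact.

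For $f=(a,b)\in V_d$, the projective surface $S_f\to\bP^1$ has discriminant $\Delta=4a^3+27b^2$, a binary form of degree $12d$. The surface is smooth if and only if every root of $\Delta$ is either simple, or double and a common root of $a$ and $b$. The singular fibres are then nodal or cuspidal respectively. A singularity at a given point $(t,x,0)$ imposes three independent affine conditions on $f$. It follows that $V_d-U_d$ is a hypersurface, and so $U_d$ is affine.

\begin{definition}
Let $\pi\colon S\to U_d$ be the universal surface. We set
\[
    \cH_d:=R^2\pi_*\mu_n,\qquad \delta_d:=\det R^2\pi_*\Qlb(1),\qquad \bL_d:=\Qlb[\cH_d^{\oplus r}]\otimes(\Qlb\oplus\delta_d),
\]
where $\Qlb[-]$ is the permutation local system of a sheaf of finite sets.
\end{definition}

The sheaf $\cH_d$ is locally free of rank $12d-2$ over $\bZ/n$. The classes of the zero section and of a fibre span a constant unimodular submodule of rank $2$, whose orthogonal complement is $\cV_d$. The local system $\delta_d$ has order at most $2$, and it will control the sign of the functional equation. All these objects are defined over $\bZ[1/6n\ell]$.

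\begin{example}\label{ex:isotrivial}
If $a=0$, then $S_f$ is smooth exactly when $b$ is squarefree. Around each root of $b$, the monodromy on the $n$-torsion of a fibre is an automorphism $\zeta$ of order six of the curve $y^2=x^3+1$. As $\zeta^2-\zeta+1=0$, the endomorphism $1-\zeta$ is invertible.
\end{example}

\begin{theorem}\label{thm:main}
There is a constant $C=C(n,r)$ such that
\[
    \dim H^i(U_d;\bL_d)\leq C^{i+1}
\]
for all $d\geq1$, all $i\geq0$ and all $p\nmid6n$.
\end{theorem}

By generic base change, the same bound then holds over $\bC$.

\subsection{Outline of the paper}

The starting point is that the surfaces of Example~\ref{ex:isotrivial} form a linear subspace of $V_d$, whose smooth members \emph{are} parametrised by a configuration space. All of $H^*(U_d;\bL_d)$ can be computed on this subspace. The price is a correction term along each stratum where $b$ has multiple roots, and a stratum of codimension $\kappa$ contributes only in degrees at least $\kappa$. We show that the correction terms are made of boundedly many local systems of Hurwitz type, to which \cite{EVW} applies.

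In Section~\ref{sec:exp} we prove bounds exponential in the height. They deal with the degrees $i>d$, and they also bound the correction terms. In Section~\ref{sec:slice} we restrict to the isotrivial surfaces. In Section~\ref{sec:local} we separate the correction terms into a local and a global factor. We finish the proof of Theorem~\ref{thm:main} in Section~\ref{sec:hurwitz}, and give the arithmetic consequences in Section~\ref{sec:app}.

\section{Exponential bounds}\label{sec:exp}

\subsection{Euler characteristics}

The local system $\bL_d$ need not be tame, because its monodromy permutes the roots of $\Delta$. We show that this is the only source of wild ramification.

We use the following formalism, due to Deligne and Vidal \cite{Vid}. Given a Galois cover of a normal variety, call an element of its group \emph{wild} if it has $p$-power order and lies in an inertia group for every normal compactification. This includes the identity. Wild elements are stable under powers and are functorial for morphisms of varieties. Let $\lambda\neq p$ be a prime. Call a virtual constructible $\bF_\lambda$-sheaf \emph{negligible} if, on the strata of some stratification, it is a virtual local system whose Brauer trace vanishes on wild elements. Vidal's theorem states that $Rg_!$ preserves negligible classes for every morphism $g$ of varieties. In particular, negligible classes have $\chi_c=0$.

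\begin{proposition}\label{prop:euler}
For every affine subspace $L\subset V_d$, we have $|\chi_c(U_d\cap L;\bL_d)|\leq C^d$.
\end{proposition}

\begin{proof}
Stratify $U_d\cap L$ by the number of double roots of $\Delta$, and let $Z$ be a stratum. Let $T\to Z$ be the finite \'etale cover whose fibre consists of one copy of each simple root and two copies of each double root.

Let $\lambda$ be a prime dividing $n$, and consider the class of the direct image of $\bF_\lambda$ under $S|_Z\to\bP^1\times Z$. Where $\Delta\neq0$, this class is $2-[R^1]$. Wild elements act trivially on $R^1$. Indeed, after extracting a twelfth root of $\Delta$, the elliptic curve is pulled back from the curve $4a^3+27b^2=1$, on which its $\lambda$-torsion is tame. Over a simple root, the class is $2$ minus a character of order at most $2$. Over a double root, it is $2$. Pushing forward to $Z$, we find that $[\cH_d/\lambda]+2-[\bF_\lambda^T]$ is negligible.

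When an element of $p$-power order acts on a free $\bZ/n$-module, its number of fixed points is determined by the Brauer traces of its powers modulo each $\lambda$. After refining the stratification, wild elements thus have as many fixed points on $(\cH_d\oplus(\bZ/n)^2)^r$ as on $((\bZ/n)^T)^r$. They act trivially on $\delta_d$. Applying Vidal's theorem to the associated permutation sheaves gives
\[
    n^{2r}\chi_c(Z;\bL_d)=2\chi_c(Z'),
\]
where $Z'$ is the total space of $((\bZ/n)^T)^r$.

A point of $Z'$ is a point of $Z$ together with a colouring of the simple roots by $n^r$ colours and of the double roots by $n^{2r}$ colours. Fix the number of finite roots of each colour, and the multiplicity and colour of $\infty$. The number of such choices is polynomial in $d$. The corresponding piece of $Z'$ parametrises the pairs $(a,b)\in L$ with a factorisation
\[
    \Delta=c\prod_\gamma u_\gamma\prod_{\gamma'}v_{\gamma'}^2,\qquad c\neq0,
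\]
into monic polynomials of given degrees. We require that $w=\prod u_\gamma\prod v_{\gamma'}$ be squarefree, that $\prod v_{\gamma'}$ divide $a$, and that $a$ vanish at $\infty$ if this is a double root. Introduce as further unknowns $c^{-1}$, the quotient of $a$ by $\prod v_{\gamma'}$, and the unique solution of $Pw+Qw'=1$ with $\deg Q<\deg w$. The piece becomes a closed subvariety of $\bA^k$ defined by $k'$ equations of degree at most $C$, with $k,k'\leq Cd$. By \cite[Theorem 5.27]{AS}, recalled in \cite{Kat}, its Euler characteristic is at most $2^{k'}\binom{k+k'}{k}(C+1)^k$ in absolute value. This is exponential in $d$.
\end{proof}

\subsection{Stalks and costalks}

Let $P$ be a complex on $\bA^k$. Restrict it successively to the hyperplanes $x_k=0,\dots,x_1=0$, using at each step either $\iota^*$ or $\iota^!$. We call the result a \emph{mixed stalk} of $P$ at the origin.

The next lemma uses the device behind Beilinson's basic lemma \cite{Bei}. Stalks of perverse sheaves have also been bounded by global invariants using characteristic cycles, see \cite{Saw}.

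\begin{lemma}\label{lem:stalk}
If $P$ is perverse, each mixed stalk has total dimension at most
\[
    \sum_{I\subset\{1,\dots,k\}}|\chi_c(A_I;P)|,
\]
where $A_I\subset\bA^k$ is defined by $x_\nu\neq1$ for all $\nu$ and $x_\nu\neq0$ for $\nu\in I$.
\end{lemma}

\begin{proof}
Let $\pr\colon Z\times\bA^1\to Z$ be a projection, and let $j_0,j_1$ be the inclusions of the complements of $Z\times\{0\}$ and $Z\times\{1\}$. The functor $\Theta=R\pr_!Rj_{1*}j_1^*$ is left t-exact by Artin's theorem. It can also be computed by extending $j_1^*P$ by zero across $\infty$ and taking the ordinary direct image along the affine morphism $Z\times(\bP^1-\{1\})\to Z$. It is therefore t-exact. We have distinguished triangles
\[
    \Theta(j_{0!}j_0^*P)\lra\Theta(P)\lra\iota^*P,\qquad \iota^!P\lra\Theta(P)\lra\Theta(Rj_{0*}j_0^*P),
\]
where $\iota$ is the inclusion of $Z\times\{0\}$. All the terms involving $\Theta$ are perverse.

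By iteration, a mixed stalk is an iterated extension of shifts of $2^k$ perverse sheaves on a point, indexed by the subsets $I$. The dimension of each one is its Euler characteristic. As $Rj_*$ and $j_!$ agree on Grothendieck groups \cite{Lau}, this is $\chi_c(A_I;P)$.
\end{proof}

\begin{corollary}\label{cor:stalk}
Let $L_\nu\subset V_{d_\nu}$ be finitely many affine subspaces, each with a choice of affine coordinates. Let $j$ be the inclusion of $\prod(L_\nu\cap U_{d_\nu})$ into $\prod L_\nu$. Each mixed stalk of $Rj_*(\boxtimes_\nu\bL_{d_\nu})$ has total dimension at most $C^{\sum d_\nu}$.
\end{corollary}

\begin{proof}
As $j$ is affine, the complex is a shifted perverse sheaf. It has the same class as $j_!(\boxtimes_\nu\bL_{d_\nu})$. With $k=\sum\dim L_\nu\leq12\sum d_\nu$, each $\chi_c(A_I;-)$ is a signed sum of at most $3^k$ Euler characteristics over products of affine subspaces. These are bounded by Proposition~\ref{prop:euler} and the K\"unneth formula.
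\end{proof}

\section{Restriction to the isotrivial surfaces}\label{sec:slice}

In this section we fix $d$, and write $j\colon U_d\hookrightarrow V_d$ and $K=Rj_*\bL_d$. Let $V'\subset V_d$ be the subspace $a=0$, and let $K'$ be the restriction of $K$ to $V'$.

The group $\bG_m$ acts on $V_d$ with weights $(4,6)$. The action lifts to the universal surface, so $K$ is equivariant. The cohomology of an equivariant complex on a cone is its stalk at the vertex \cite{Spr}. Applying this to both $V_d$ and $V'$, we obtain
\begin{equation}\label{eq:contraction}
    R\Gamma(U_d;\bL_d)\cong K_0\cong R\Gamma(V';K').
\end{equation}
The first isomorphism and Corollary~\ref{cor:stalk} give the following.

\begin{proposition}\label{prop:total}
We have $\sum_i\dim H^i(U_d;\bL_d)\leq C^d$.\qed
\end{proposition}

We now stratify $V'$. The origin is a stratum, of codimension $6d+1$. A non-zero $b\in V'$ has a root of some order $m_0\geq0$ at $\infty$, and can be written
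\[
    b=c\,h(t)\prod_{\nu=1}^s(t-z_\nu)^{m_\nu},\qquad m_1,\dots,m_s\geq2.
\]
Here $c\neq0$, the $z_\nu$ are distinct, and $h$ is monic and squarefree with $h(z_\nu)\neq0$. Fix $m_0$ and the multiset $\{m_1,\dots,m_s\}$. Let $Y$ be the product of $\bG_m$ with the space of configurations in $\bA^1$ labelled by the multiplicities. It is smooth over $\bZ$. The map $\iota_Y\colon Y\to V'$ is a universal homeomorphism onto a locally closed stratum, which we identify with $Y$. We set
\[
    \kappa=\kappa(Y)=m_0+\sum_{\nu\geq1}(m_\nu-1),\qquad \mu=\sum_{\nu\geq0}m_\nu,\qquad M=\deg h=6d-\mu.
\]
Thus $\kappa$ is the codimension of $Y$ and $s\leq\mu\leq2\kappa$. There are at most $C^{i+1}$ strata with $\kappa\leq i$. We write $\cN^e_Y$ for the $e$-th cohomology sheaf of $\iota_Y^!K'$.

\begin{proposition}\label{prop:strata}
For every $i\geq0$,
\[
    \dim H^i(U_d;\bL_d)\leq\sum_Y\ \sum_{e=\kappa(Y)}^{i}\dim H^{i-e}(Y;\cN_Y^e).
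\]
\end{proposition}

\begin{proof}
The complex $K$ lies in ${}^pD^{\geq10d+2}$. By Artin's theorem, restriction to a hyperplane lowers such a bound by at most one. As $V'$ is defined by $4d+1$ linear equations, $K'$ lies in ${}^pD^{\geq\dim V'}$. Hence $\cN^e_Y=0$ for $e<\kappa(Y)$. We conclude using~\eqref{eq:contraction} and the local cohomology spectral sequence of the stratification.
\end{proof}

\section{The correction terms}\label{sec:local}

Throughout this section, $Y$ is a stratum with $\kappa\leq d$. The index $\nu$ runs over $0,\dots,s$, with $0$ omitted when $m_0=0$. We use the local coordinates $\tau_0=1/t$ and $\tau_\nu=t-z_\nu$. Near the $\nu$-th point, $b=u_\nu\tau_\nu^{m_\nu}$ for a unit $u_\nu$. Let $\tY\to Y$ be the finite \'etale cover obtained by ordering the $z_\nu$ and extracting sixth roots of the $u_\nu(0)$.

Let $\tV$ be the space of triples consisting of a point of $\tY$, a polynomial $a$ of degree at most $4d$, and monic polynomials $\beta_\nu$ of degrees $m_\nu$. It contains $\tY$ as the locus where $a=0$ and $\beta_\nu=\tau^{m_\nu}$. It maps to $V_d$ by setting
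\[
    b=c\,h(t)\cdot t^{m_0}\beta_0(1/t)\prod_{\nu\geq1}\beta_\nu(t-z_\nu).
\]
The factors are coprime along $\tY$, so this map is smooth of relative dimension $s$ there.

We next define a local system $\bM$ on $\tY$. Let $\fo$ be the ring of Witt vectors of $\Fbar$, and choose $e_1,e_2,\ldots\in\fo$ with distinct reductions. Consider the family over $\tY_\fo\times\bA^1$ given by
\begin{equation}\label{eq:arc}
    a=0,\qquad\beta_\nu=(\tau-\varepsilon e_1)\cdots(\tau-\varepsilon e_{m_\nu}).
\end{equation}
In a neighbourhood of the divisor $\varepsilon=0$, the form $b$ is squarefree away from that divisor, so $\bL_d$ pulls back to a local system there. The generic points of the divisor have characteristic zero. By Abhyankar's lemma \cite[XIII 5.2]{SGA1}, the local system extends across it after extracting a root of $\varepsilon$. We let $\bM$ be the restriction of this extension to $\varepsilon=0$. It is a local system on $\tY_\fo$ with finite monodromy.

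The goal of this section is the following result.

\begin{proposition}\label{prop:local}
Each $\cN_Y^e$ is a local system. Its pullback to $\tY$ is a direct summand of a sum of at most $C^{\kappa}$ copies of $\bM$.
\end{proposition}

We shall work with formal neighbourhoods. This is legitimate because direct images, and hence the functors $\iota^!$, commute with base change along regular morphisms. This follows from smooth base change and Popescu's theorem, see \cite[XIV]{ILO}.

\subsection{Comparing local monodromies}

We first show that the local monodromy of a large surface is controlled by that of a small one with the same singularities.

\begin{lemma}\label{lem:compare}
Let $R$ be a complete regular local ring with residue field $\Fbar$. Let $\bar\eta$ be a geometric generic point and $\Gamma$ its Galois group. Let $S$ and $S'$ be proper flat families of surfaces over $R$ with smooth generic fibres. Assume that:
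\begin{enumerate}
\item the special fibres $S_0$ and $S'_0$ are smooth outside finite sets $\{s_\nu\}$ and $\{s'_\nu\}$, and there are $R$-isomorphisms $\widehat\cO_{S,s_\nu}\cong\widehat\cO_{S',s'_\nu}$;
\item $H^1(S'_0-\{s'_\nu\};\bZ/n)=0$.
\end{enumerate}
Then for every $v\in H^2(S_{\bar\eta};\bZ/n)$ there is a $v'\in H^2(S'_{\bar\eta};\bZ/n)$ whose stabiliser in $\Gamma$ fixes $v$. Moreover, $\Gamma$ acts by the same character on $\det R\Gamma(S_{\bar\eta};\bF_\ell)$ and $\det R\Gamma(S'_{\bar\eta};\bF_\ell)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the restriction to $S_0$ of the direct image of $\bZ/n$ from $S_{\bar\eta}$. By proper base change, $H^*(S_{\bar\eta})=H^*(S_0;\Psi)$. By local acyclicity, the cone $\Phi$ of $\bZ/n\to\Psi$ is supported at the $s_\nu$.

As in Deligne's construction of the variation \cite[XIII 1.4]{SGA7}, for $g\in\Gamma$ the endomorphism $g-1$ of $\Psi$ factors canonically through a map $\Phi\to\Psi$. We obtain maps $\var_g\colon H^2(\Phi_{s_\nu})\to H^2_{s_\nu}(\Psi)$ such that $g-1$ is the composition
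\[
    H^2(S_{\bar\eta})\lra\bigoplus_\nu H^2(\Phi_{s_\nu})\xrightarrow{\ \var_g\ }\bigoplus_\nu H^2_{s_\nu}(\Psi)\lra H^2(S_{\bar\eta}).
\]
The middle arrow depends only on the completed local rings, so it is the same for $S$ and $S'$.

For $S'$, the last arrow is injective, because its kernel is a quotient of the group in (2). The first arrow is surjective, because its cokernel embeds in
\[
    H^3(S'_0)=H^3_c(S'_0-\{s'_\nu\}),
\]
which is dual to the group in (2). Choose $v'$ with the same image as $v$ in $\bigoplus H^2(\Phi_{s_\nu})$. If $g$ fixes $v'$, then $\var_g$ kills this image, and so $g$ fixes $v$.

Finally, $\Gamma$ acts trivially on $R\Gamma(S_0)$ and $R\Gamma(S'_0)$. With coefficients in $\bF_\ell$, both determinants are therefore equal to $\bigotimes_\nu\det\Phi_{s_\nu}$.
\end{proof}

\subsection{The local models}

For each $\nu$, choose a squarefree polynomial $u^0_\nu(\tau)$ of degree $5m_\nu$ with $u^0_\nu(0)=1$. Let $D_\nu\subset V_{m_\nu}$ be the affine subspace of the surfaces
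\begin{equation}\label{eq:model}
    y^2=x^3+\alpha(\tau)x+u_\nu^0(\tau)\beta(\tau),
\end{equation}
where $\deg\alpha<m_\nu$ and $\beta$ is monic of degree $m_\nu$. Its origin is the point $\alpha=0$, $\beta=\tau^{m_\nu}$. The surface over the origin is smooth outside $x=y=\tau=0$.

The complement of that point has $H^1(-;\bZ/n)=0$. Indeed, a $\bZ/n$-torsor is trivial on the geometric generic fibre, since the monodromy around a root of $u^0_\nu$ has no invariants by Example~\ref{ex:isotrivial}. So the torsor generically comes from $\bP^1$, and its restriction to the zero section shows that it is trivial.

Let $\widehat D$ be the spectrum of the completed local ring of $\prod D_\nu$ at the origin. Let $A$ be the completion of the coordinate ring of $\tV$ along $\tY$, and set $B=\Spec A$. Thus $A$ is a power series ring over $\cO(\tY)$. We write $\fm\subset A$ for the ideal of $\tY$ and $I\subset\fm$ for the ideal generated by the coefficients of $a$.

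\begin{lemma}\label{lem:normalform}
There is a regular morphism $\rho\colon B\to\widehat D$, equal to $(0,(\beta_\nu))$ modulo $I$, with the following property. For each $\nu$, the completion of the universal surface over $B$ along $\fm=x=y=\tau_\nu=0$ is $B$-isomorphic to the corresponding completion of the pullback of~\eqref{eq:model}.
\end{lemma}

\begin{proof}
We drop the index $\nu$. The equation is $y^2=x^3+ax+u\beta$, with $u$ a unit of $A[[\tau]]$. By the definition of $\tY$, we have $u/u^0=w^6$ for some unit $w$. Rescaling $x$ by $w^2$ and $y$ by $w^3$ gives
\[
    y^2=x^3+aw^{-4}x+u^0\beta.
\]
Modulo $I$, this has the required form.

Let $F_0=y^2-x^3-u^0\tau^m$. The ideal $(F_0,\partial_xF_0,\partial_yF_0)$ is $(x^2,y,\tau^m)$. The elements $x\tau^k$ and $u^0\tau^k$ with $k<m$ form a basis of the quotient by it. Suppose that the equation has the form~\eqref{eq:model} up to an error with coefficients in $I\fm^e$. Expand the error in terms of $F_0$, $\partial_xF_0$, $\partial_yF_0$ and this basis. These terms are absorbed by multiplying the equation by a unit, changing $x$ and $y$, and modifying $\alpha$ and $\beta$. The new error has coefficients in $I\fm^{e+1}$. The process converges, and defines $\rho$.

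Modulo $\fm^2$, the polynomial $\alpha_\nu$ is the truncation of $aw_\nu^{-4}$ at order $m_\nu$. As $\mu\leq2d$, these jets of $a$ at the different points are independent. The components of $\rho$ are therefore part of a system of formal coordinates of $A$ over $\cO(\tY)$, locally on $\tY$. Hence $\rho$ is regular.
\end{proof}

We write $B^\circ$ and $\widehat D^\circ$ for the open subsets over which the surfaces are smooth, and $j$ for their inclusions. Every closed point of $B$ lies in $\tY$, so the lemma gives $B^\circ=\rho^{-1}(\widehat D^\circ)$. In what follows, $W$ runs over the irreducible constituents of $\boxtimes_\nu\bL_{m_\nu}$ on $\widehat D^\circ$, up to isomorphism. All these local systems have finite monodromy, and so are semisimple.

\begin{lemma}\label{lem:product}
There are local systems $N_W$ on $\tY$ such that
\[
    \bL_d|_{B^\circ}\cong\bigoplus_W\rho^*W\otimes N_W,
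\]
where $N_W$ is pulled back along the projection $B\to\tY$.
\end{lemma}

\begin{proof}
Let $R$ be the completed local ring of $B$ at a closed point, and let $R^\circ\subset\Spec R$ be the preimage of $B^\circ$. Apply Lemma~\ref{lem:compare} to the universal surface and to the disjoint union of the pullbacks of~\eqref{eq:model}. Applying it to each entry of an $r$-tuple, we see that every Galois orbit in $\cH_d^{\oplus r}$ is a quotient of an orbit in $\bigoplus_\nu\rho^*\cH_{m_\nu}^{\oplus r}$. We also get $\delta_d\cong\bigotimes_\nu\rho^*\delta_{m_\nu}$. So every irreducible constituent of $\bL_d|_{R^\circ}$ occurs in some $\rho^*W$.

By regular base change for $j_*\mathcal{H}om(W,W')$, the $\rho^*W$ remain irreducible and pairwise non-isomorphic on $R^\circ$. Hence $\bL_d|_{R^\circ}$ is a direct sum of copies of them.

Define $N_W$ as the restriction of $j_*\mathcal{H}om(\rho^*W,\bL_d)$ to $\tY$. Since $\rho$ sends $\tY$ to the origin, regular base change shows that $N_W$ is constant on the completion of $\tY$ at each closed point. It is therefore a local system. As the pair $(B,\tY)$ is henselian, the identity of $N_W$ extends to a map $N_W\to j_*\mathcal{H}om(\rho^*W,\bL_d)$ on $B$. The resulting evaluation map $\bigoplus\rho^*W\otimes N_W\to\bL_d$ is an isomorphism on each $R^\circ$, hence on $B^\circ$.
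\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
For each $W$, restrict $Rj_*W$ to the locus $\alpha=0$ of $\widehat D$, and let $Q(W)$ be the costalk of the result at the origin. It is a direct summand of a mixed stalk of $Rj_*(\boxtimes_\nu\bL_{m_\nu})$. By Corollary~\ref{cor:stalk}, its total dimension is at most $C^\mu$.

Let $B'\subset B$ be the locus $a=0$. The map $\rho$ restricts to the projection from $B'$ to the locus $\alpha=0$. This projection is regular, and its fibre over the origin is $\tY$. By Lemma~\ref{lem:product} and regular base change,
\[
    (\tY\hookrightarrow B')^!\,(K'|_{B'})\cong\bigoplus_WQ(W)\otimes N_W.
\]
The left-hand side can also be computed on the locus $a=0$ of $\tV$, which is smooth of relative dimension $s$ over $V'$ near $\tY$. It is thus the pullback of $\iota_Y^!K'[-2s]$ to $\tY$. We conclude that $\cN_Y^e$ is a local system, with pullback
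\[
    \bigoplus_WH^{e+2s}(Q(W))\otimes N_W.
\]

Now restrict Lemma~\ref{lem:product} to the family~\eqref{eq:arc}. Its composition with $\rho$ is a single arc $\Spec\Fbar[[\varepsilon]]\to\widehat D$, independent of the point of $\tY$. After extracting the root of $\varepsilon$ used to define $\bM$, the sheaf $\bL_d$ is unramified. So each $W$ with $N_W\neq0$ becomes constant on the punctured arc. Setting $\varepsilon=0$ gives $\bM\cong\bigoplus_WN_W^{\oplus\operatorname{rk}W}$ over $\Fbar$. The proposition follows, as $\mu\leq2\kappa$.
\end{proof}

\section{Comparison with Hurwitz spaces}\label{sec:hurwitz}

We keep the notation of the last section, and we fix an embedding $\fo\subset\bC$. We now bound the cohomology of $\cN=\cN_Y^e$ by topological means.

\begin{lemma}\label{lem:lift}
The local system $\cN$ extends to $Y_\fo$. The extension has the same cohomology on $Y_{\Fbar}$ and on $Y(\bC)$, and its pullback to $\tY(\bC)$ is a summand of at most $C^\kappa$ copies of $\bM$.
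\end{lemma}

\begin{proof}
The cover of $Y_\fo$ which orders all the finite roots is the product of $\bG_m$ with an ordered configuration space. It is the complement of a relative normal crossings divisor in a smooth projective $\fo$-scheme. By Abhyankar's lemma, a local system with finite monodromy on it is tame along this divisor. It therefore has the same cohomology over $\fo$, over $\Fbar$ and over $\bC$ \cite[XIII 2.1.11]{SGA7}. Taking invariants, the same holds for $Y$, and for its finite \'etale covers.

In degree zero, this shows that $\pi_1(Y_{\Fbar})\to\pi_1(Y_\fo)$ is surjective, and likewise for the components of $\tY$. The kernel lies in the fundamental group of a component of $\tY_{\Fbar}$, and it acts trivially on $\bM$. By Proposition~\ref{prop:local}, it acts trivially on $\cN$. The lemma follows.
\end{proof}

Let $G=(\bZ[\zeta]/n)^r\rtimes\langle\zeta\rangle$, with $\zeta$ as in Example~\ref{ex:isotrivial}, and let $\fc\subset G$ be the preimage of $\zeta$. The braid group $\Br_k$ acts on $\fc^k$ by the Hurwitz action.

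The set $\fc$ generates $G$. If a subgroup $G'$ meets $\fc$, then $G'\cap\fc$ is a coset of the $\zeta$-stable group $G'\cap(\bZ[\zeta]/n)^r$. As $1-\zeta$ is bijective on this group, $G'\cap\fc$ is a single conjugacy class of $G'$. This is the non-splitting condition of \cite{EVW}.

Under that condition, \cite[Theorem 6.1]{EVW} shows that $\dim H^i(\Br_k;\bQ[\fc^k])$ is periodic in $k$, with a fixed period, once $k$ exceeds a linear function of $i$. This dimension is always at most $(2\#G)^k$, by \cite[Proposition 2.5]{EVW}. Hence
\begin{equation}\label{eq:EVW}
    \dim H^i(\Br_k;\bQ[\fc^k])\leq C^{i+1}\qquad\text{for all }i\text{ and }k.
\end{equation}

\begin{lemma}\label{lem:disc}
Fix a point of $Y(\bC)$ and a closed disc in $\bC$ containing $k$ of the roots of $h$ in its interior, and no other root of $b$. Let $\Br_k\to\pi_1(Y(\bC))$ be given by moving these roots inside the disc. The restriction of $\cN$ to $\Br_k$ is a summand of at most $C^{\kappa+M-k+1}$ copies of $\Qlb[\fc^k]$.
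\end{lemma}

\begin{proof}
The moving roots do not wind around the $z_\nu$, so $\Br_k$ lifts to $\tY$. By Lemma~\ref{lem:lift}, it suffices to prove the statement for $\bM$. As a representation of $\Br_k$, this is the fibre of $\bL_d$ at the surface~\eqref{eq:arc} for a small $\varepsilon\neq0$. That surface is $y^2=x^3+b$ with $b$ squarefree.

The monodromy is $\bQ(\zeta)$-linear on the primitive part of its rational cohomology. It therefore has positive determinant, and $\delta_d$ is trivial.

As $1-\zeta$ is invertible, the fibre of $\cV_d^{\oplus r}$ is the first cohomology group of $\bP^1-\{b=0\}$ with coefficients in $(\bZ[\zeta]/n)^r$, each root acting by $\zeta$. Choose a base point on the boundary of the disc. The cocycles are the $6d$-tuples of elements of $\fc$ with product $1$, and $\Br_k$ acts on the first $k$ entries by the Hurwitz action. The fibre of $\cV_d^{\oplus r}$ is thus a quotient of an invariant subset of $\fc^k\times\fc^{6d-k}$, with trivial action on the second factor. It remains to note that $\cH_d=\cV_d\oplus(\bZ/n)^2$ and $6d-k=\mu+M-k$.
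\end{proof}

\begin{proposition}\label{prop:stratumbound}
If $\kappa(Y)\leq d$, then $\dim H^i(Y;\cN_Y^e)\leq C^{i+\kappa+1}$ for all $i$ and $e$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lift} we may work on $Y(\bC)$. Forgetting $h$ gives a fibre bundle with fibre $F=\Conf_M(\bC-\{z_1,\dots,z_s\})$. Its base is the product of $\bC^*$ with a labelled configuration space of $s$ points. The Fox--Neuwirth decomposition divides the base into at most $2^{s+\mu+1}$ open cells. The cohomology of the base with coefficients in a local system thus has dimension at most $2^{s+\mu+1}$ times the rank. By the Serre spectral sequence, it suffices to bound $H^i(F;\cN)$.

Cut $\bC$ along $s$ disjoint rays from the $z_\nu$ to infinity, and stratify $F$ by the number $w$ of points lying on the rays. The $w$-th stratum is a submanifold of real codimension $w$ with trivial normal bundle. It has at most $2^{w+s}$ components, each homeomorphic to $\bR^w\times\Conf_{M-w}(\bR^2)$. The Gysin sequences, Lemma~\ref{lem:disc} and~\eqref{eq:EVW} give
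\[
    \dim H^i(F;\cN)\leq\sum_{w=0}^i2^{w+s}\cdot C^{\kappa+w+1}\cdot C^{i-w+1}.
\]
This is a bound of the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $i>d$, use Proposition~\ref{prop:total}. If $i\leq d$, the sum in Proposition~\ref{prop:strata} has at most $C^{i+1}$ terms, and they all have $\kappa\leq i\leq d$. Each term is at most $C^{i+1}$ by Proposition~\ref{prop:stratumbound}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Moments of Selmer groups}

Let $q$ be coprime to $6n$ and let $f\in U_d(\bF_q)$. The fibres of $S_f$ are irreducible, so the smooth locus $\cE$ of $S_f\to\bP^1$ is the N\'eron model of $E_f$ and has connected fibres. Consequently
\[
    \Sel_n(E_f)\cong H^1(\bP^1_{\bF_q};\cE[n])\cong(\cV_d)_f^{\mathrm{Frob}},
\]
see \cite{Lan,FLR}. We also need the following description of the monodromy.

\begin{theorem}[de Jong--Friedman \cite{dJF}, Landesman \cite{Lan}, see also \cite{FLR}]\label{thm:monodromy}
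Let $d\geq2$. The sheaf $\cV_d$ carries a quadratic form $Q$, preserved by the arithmetic monodromy. Its fibres are isometric to the reduction modulo $n$ of the sum of $2d-2$ hyperbolic planes and $d$ copies of $-E_8$. The geometric monodromy group contains the group $\Omega$ of isometries with trivial Dickson invariant and spinor norm. The local system $\delta_d$ is geometrically non-trivial.
\end{theorem}

The resulting count of components is standard.

\begin{lemma}\label{lem:orbits}
Let $H$ be a $\bZ/n$-module with $r$ generators, and let $d\geq r+2$. The cover of $U_d$ with fibre $\Inj(H,\cV_d)$ has $\#\Sym^2H$ geometric components, each defined over $\bF_q$. For $H=\bZ/n$, they are indexed by the value of $Q$ on the image of $1$.
\end{lemma}

\begin{proof}
We count the orbits of $\Omega$, for which we may assume that $n$ is a power of a prime $\lambda$. Write $H=\bigoplus\bZ/e_i$ with $e_i>1$. An injection sends the generators to $(n/e_i)w_i$, where the $w_i$ are independent modulo $\lambda$ and $w_i$ is well defined modulo $e_i$. It has invariants $Q(w_i)\bmod e_i$ and $(w_i,w_j)\bmod\gcd(e_i,e_j)$ for $i<j$. There are $\#\Sym^2H$ possible values, and they all occur inside a sum of $r$ hyperbolic planes.

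If two injections have the same invariants, unimodularity and Hensel's lemma allow us to choose the $w_i$ so that these quantities agree modulo $n$. Witt's theorem over local rings \cite[\S4]{Kne} then gives an isometry between the two injections. The orthogonal complement of the $w_i$ contains a hyperbolic plane, so this isometry can be corrected to lie in $\Omega$. The orbits of $\Omega$ are therefore those of the full orthogonal group, and we conclude by Theorem~\ref{thm:monodromy}.
\end{proof}

\begin{theorem}\label{thm:moments}
Let $q>C$ be coprime to $6n$, and let $d\geq r+2$. Averaging over $f\in U_d(\bF_q)$, the following hold with an error of at most $C/\sqrt q$.
\begin{enumerate}
\item If $H$ is a $\bZ/n$-module with $r$ generators, then $\#\Inj(H,\Sel_n(E_f))$ has average $\#\Sym^2H$. Each component in Lemma~\ref{lem:orbits} contributes $1$.
\item The size of $\Sel_n(E_f)$ has average $\sigma(n)$.
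\item The sign $\delta_d(\mathrm{Frob}_f)$ has average $0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the constant sheaf, or $\delta_d$, or the permutation sheaf of a component in Lemma~\ref{lem:orbits}. It is a self-dual summand of $\bL_d$ with finite monodromy. Let $N=10d+2$. By Poincar\'e duality and Theorem~\ref{thm:main}, the group $H_c^{2N-i}(U_d;\mathcal F)$ has dimension at most $C^{i+1}$. By Deligne's theorem \cite{Del}, its Frobenius eigenvalues have absolute value at most $q^{N-i/2}$. The trace formula gives
\[
    \bigg|q^{-N}\sum_{f\in U_d(\bF_q)}\operatorname{tr}(\mathrm{Frob}_f\mid\mathcal F)-\dim H^0(U_d;\mathcal F)\bigg|\leq\sum_{i\geq1}C^{i+1}q^{-i/2}.
\]
For $q>4C^2$, the right-hand side is at most $2C^2/\sqrt q$. The constant sheaf shows that
\begin{equation}\label{eq:density}
    \#U_d(\bF_q)=q^N\big(1+O(q^{-1/2})\big)
\end{equation}
uniformly in $d$, and the other sheaves give (1) and (3). Summing (1) over $H=\bZ/e$ for $e\mid n$ gives (2).
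\end{proof}

\subsection{Ranks}

An elliptic curve over $\bF_q(t)$ has \emph{height} $d$ if its minimal discriminant has degree $12d$. We count curves up to isomorphism.

The rank is at most the analytic rank, and the Birch and Swinnerton-Dyer conjecture holds when they are equal \cite{Tat,Mil}. They are equal when the analytic rank is $1$, by the Gross--Zagier formula over function fields \cite{Ulm,Qiu}. It thus suffices to study analytic ranks.

\begin{theorem}\label{thm:ranks}
Let $\varepsilon>0$. There is a $q_0$ such that, for all $q\geq q_0$ coprime to $6$ and all $d\geq4$, the proportions of elliptic curves of height $d$ over $\bF_q(t)$ with analytic rank $0$ and with analytic rank $1$ are both within $\varepsilon$ of $1/2$. Moreover, if $\mathrm{rk}(d,q)$ denotes the average rank of these curves, then
\[
    \lim_{\substack{q\to\infty\\ (q,6)=1}}\ \limsup_{d\to\infty}\ \big|\mathrm{rk}(d,q)-\tfrac12\big|=0.
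\]
\end{theorem}

\begin{proof}
Curves of height $d$ are the orbits of $\bF_q^*$ on the minimal equations in $V_d(\bF_q)$. The stabiliser is $\{\pm1\}$ unless $a=0$ or $b=0$, and it always has order at most $6$. By~\eqref{eq:density}, we may thus compute proportions on $U_d(\bF_q)$, at the cost of an error $O(q^{-1/2})$.

Choose two primes larger than $10/\varepsilon$ and $5$, and let $\lambda$ be one of them which does not divide $q$. We take $n=\ell=\lambda$ and $r=2$. The analytic rank of $E_f$ is the multiplicity of $1$ as an eigenvalue of the Frobenius $g$ on the primitive part of $H^2(S_f;\bZ_\lambda(1))$. This lattice has even rank and $g$ is an isometry, so the parity of the analytic rank is given by $\det g$. By Theorem~\ref{thm:moments}(3), each parity occurs with proportion $1/2+O(q^{-1/2})$.

Modulo $\lambda$, the kernel of $g-1$ is $\Sel_\lambda(E_f)$ and its image is the orthogonal complement of that kernel. Suppose that $\Sel_\lambda(E_f)$ has dimension at most $1$ and contains no non-zero isotropic vector. Then the kernel and the image meet trivially, so $1$ is an eigenvalue of multiplicity at most $1$. The analytic rank is then at most $1$.

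By Theorem~\ref{thm:moments}(1), the proportion of $f$ failing one of these two conditions is at most
\[
    \frac{\#\Sym^2(\bF_\lambda^2)}{\#\mathrm{GL}_2(\bF_\lambda)}+\frac1{\lambda-1}+O(q^{-1/2})\leq\frac4\lambda
\]
for large $q$. This proves the first statement.

For the second, it remains to bound the contribution of the exceptional curves. For $f\in U_d(\bF_q)$, the rank is at most $k=\dim\Sel_\lambda(E_f)$, and $k\leq2\lambda^{k-2}$ when $k\geq2$. The exceptional $f$ in $U_d(\bF_q)$ thus contribute at most $4/\lambda+2\lambda^{-2}(\lambda+1)+O(q^{-1/2})$ to the average rank.

The curves not coming from $U_d(\bF_q)$ have proportion $O(q^{-1/2})$. By \cite{HLN}, the limit superior as $d\to\infty$ of the average of $2^{\mathrm{rank}}$ over all curves is bounded uniformly for large $q$. By the Cauchy--Schwarz inequality, these curves contribute $O(q^{-1/4})$ in the limit. We conclude by letting $q\to\infty$ and then $\varepsilon\to0$.
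\end{proof}

\end{document}
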